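\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\OO}{\mathcal O}
\newcommand{\ls}{\leqslant}
\newcommand{\gs}{\geqslant}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\ord}{ord}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Four unknowns for Hilbert's Tenth Problem]
{Four unknowns for Hilbert's Tenth Problem over $\Z[1/N]$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $N$ be a positive integer with at least two distinct prime factors. We prove that no algorithm decides whether a polynomial equation with integer coefficients in four unknowns has a solution in $\Z[1/N]$. For example, it is undecidable whether such an equation can be solved in terminating decimals. Over $\Z$, the smallest number of unknowns known to give undecidability is five. Our method imposes arbitrarily many multiplicative congruences on certain greatest common divisors, none of which is an unknown of the equation. It rests on Lucas sequences and on the Green--Tao--Ziegler theorem.
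\end{abstract}
\maketitle

\section{Introduction}

For a ring $R\supseteq\Z$, Hilbert's Tenth Problem (HTP) over $R$ is the problem of deciding whether a given polynomial with integer coefficients has a zero with coordinates in $R$. Its restriction to polynomials in $n$ variables is called $\exists^n$ over $R$.

Building on the work of Davis, Putnam and Robinson \cite{DPR}, Matiyasevich \cite{M70} proved in 1970 that HTP over $\Z$ is undecidable. Since then much effort has gone into finding the number of unknowns at which undecidability begins. Over $\N=\{0,1,2,\ldots\}$, Matiyasevich and Robinson \cite{MR} reached 13 unknowns, and Matiyasevich reached 9 (see Jones \cite{J82}). Over $\Z$, Sun proved the following result.

\medskip
\noindent{\bf The 11 Unknowns Theorem} (Sun \cite{S21}). {\it $\exists^{11}$ over $\Z$ is undecidable.}
\medskip

In 2026 Sun \cite{S26a} lowered the numbers for $\N$ and $\Z$ to 8 and 9. As reported in \cite{S26b}, Sun and Xie then proved that $\exists^5$ over $\Z$ is undecidable. A conjecture in \cite{S21} would imply the same for $\exists^3$ over $\Z$.

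One motivation given in \cite{S21} is to obtain small numbers of unknowns over other rings. The usual route is to define $\Z$ in the ring and then appeal to a result over $\Z$, and this costs additional unknowns. Zhang \cite{Zh} obtained 13 unknowns over the integer rings of quadratic fields. Following the negative solution of HTP over $\Q$ in \cite{OAI}, Sun \cite{S26b} obtained 27 unknowns over $\Q$. The finitely generated subrings of $\Q$ are the rings $\Z[1/N]$, and HTP over each of them has long been known to be undecidable (cf. \cite{Sh}).

In this paper we work directly in $\Z[1/N]$, and we get below the best bound known for $\Z$ itself.

\begin{theorem}[The 4 Unknowns Theorem]\label{Th1.1}
Let $N$ be a positive integer with at least two distinct prime factors. Then $\exists^4$ over $\Z[1/N]$ is undecidable. More precisely, from any polynomial $Q_0$ with integer coefficients, in any number of variables, one can compute $Q_1\in\Z[z_1,z_2,z_3,z_4]$ such that
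$$Q_0\ \text{has a zero over}\ \Z\iff Q_1\ \text{has a zero over}\ \Z[1/N].$$
\end{theorem}

The four unknowns range over the whole ring, with no condition of positivity, nonvanishing or coprimality. We deduce Theorem \ref{Th1.1} from a statement about integral points on affine threefolds.

\begin{theorem}\label{Th1.2}
Let $N$ be as in Theorem \ref{Th1.1}. From any polynomial $Q_0$ with integer coefficients one can compute a closed subvariety $V$ of an affine space over $\Q$, with $\dim V\ls3$, such that $Q_0$ has a zero over $\Z$ if and only if $V$ has a point with coordinates in $\Z[1/N]$.
\end{theorem}

\begin{corollary}\label{Cor1.3}
Let $N$ be as in Theorem \ref{Th1.1}.

{\rm (i)} It is undecidable whether a homogeneous polynomial in $\Z[z_0,\ldots,z_4]$ has an integral zero in which $z_0$ is a power of $N$.

{\rm (ii)} It is undecidable whether $Q(z_1^2,z_2^2,z_3^2,z_4^2)=0$ is solvable over $\Z[1/N]$, where $Q$ is a given polynomial with integer coefficients.
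\end{corollary}

\begin{remark}
We do not settle $\exists^4$ over $\Z$, or over $\Z[1/p]$ with $p$ prime. The proof needs two inverted primes, for the reasons given in Remark \ref{Rem5.4}. Also, the degree of $Q_1$ depends on $Q_0$.
\end{remark}

We now describe the method. The three dimensions of $V$ correspond to two indices $n,k$ of a Lucas sequence and a ratio $X:Y$. We consider many linear forms $L(X,Y)$ whose coefficients depend on $n$. Each $L$ is required to divide the product of some Lucas numbers depending on $n$ and a cyclotomic expression depending on $k$. Apart from primes dividing $N$, the value of $L$ is then a product of certain greatest common divisors and of primes which are congruent to $\pm1$ modulo a high power of a prime factor of $N$. Comparing two such forms gives a multiplicative congruence among the greatest common divisors. Any number of these congruences can be imposed without a new unknown. Some of the greatest common divisors are forced to be Lucas numbers, and a linear relation among those supplies addition. A further comparison makes the modulus so large that the final congruence is an equality.

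The use of divisibility properties of Lucas sequences in HTP goes back to Robinson and Matiyasevich (cf. \cite{M70,MR}). Forcing the prime factors of a number into the classes $\pm1$ by an element of large order is the classical device behind the primality tests of Proth, Pocklington and Lehmer (cf. \cite{L30}). Linear patterns of primes were brought into the study of HTP by Koymans and Pagano \cite{KP}, for a different purpose. Theorem \ref{Th3.2} is a relative of the relation-combining theorem in \cite{MR}, and of the bounds for the number of unknowns in terms of dimension given by Daans, Dittmann and Fehm \cite{DDF}.

Section 2 collects the facts on Lucas sequences that we need, and Section 3 contains two auxiliary theorems. In Section 4 we code a Diophantine equation by monomial congruences. In Section 5 we prove the two key theorems, and Section 6 completes the proofs of the results above.

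Throughout, $N$ is fixed, $R=\Z[1/N]$, and $S$ is the set of prime factors of $N$. We let $p$ be the least element of $S$, and $P$ the product of the others. Thus $P$ is odd and $P>1$. We put $\Z_P=\prod_{\ell\mid P}\Z_\ell$. For a nonzero integer $n$ and $\sigma\in\{p,P\}$, we write $n_\sigma$ for the largest divisor of $n$ composed of prime factors of $\sigma$. Congruences between rational numbers are understood locally at the primes dividing the modulus.

\section{Some lemmas on Lucas sequences}

Fix an integer $s\gs3$ with $p^s>P^3$, and put
$$A=2-P^3/p^s.$$
Let $\tau$ be a root of $T^2-AT+1$. Our Lucas sequences are
$$u_n=\frac{\tau^n-\tau^{-n}}{\tau-\tau^{-1}}\quad\text{and}\quad v_n=\tau^n+\tau^{-n}\qquad(n\in\Z),$$
with values in $\Z[1/p]$. As $1<A<2$, the field $K=\Q(\tau)$ is imaginary quadratic and $|\tau|=1$. Let $-d$ be its discriminant, let $\chi$ be the associated character modulo $d$, and put $\OO=O_K[1/p]$. Then $\tau$ is a unit of $\OO$, and $\chi(-1)=-1$.

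Since $\ord_pA=-s$, we may embed $K$ in $\Q_p$ so that $\ord_p\tau=-s$. In particular $\chi(p)=1$. The $p$-adic unit $\eta=p^s\tau$ is not a root of unity. With $e_1=\ord_p(\log\eta)$, we have
\begin{equation}\label{2.1}
\eta^j=\exp(j\log\eta)\ \ \text{and}\ \ \ord_p(\eta^j-1)=\ord_pj+e_1\quad\text{if}\ 2p(p-1)\mid j.
\end{equation}
Each prime $\ell\mid P$ ramifies in $K$, because $(\tau-1)^2=\tau(A-2)$ has $\ell$-adic order $3$. It follows that
\begin{equation}\label{2.2}
\ord_\ell(\tau^j-1)=\tfrac32+\ord_\ell j,\quad \ord_\ell u_j=\ord_\ell j,\quad v_j\equiv2\pmod{\ell^3}.
\end{equation}
For $i\equiv j\pmod2$ we have the identities
\begin{equation}\label{2.3}
u_i-u_j=v_{(i+j)/2}u_{(i-j)/2},\qquad v_i-v_j=(A^2-4)u_{(i+j)/2}u_{(i-j)/2}.
\end{equation}

For a prime $q\nmid pd$, put $q^*=\chi(q)q$. This is the one of $\pm q$ at which $\chi$ takes the value $1$. The elements of norm one in $\OO/q\OO$ form a cyclic group $\mathcal T_q$ of order $|q^*-1|$. Let $\rho(q)$ be the order of $\tau$ in $\mathcal T_q$. It is also the order of $\tau$ modulo any prime $\mathfrak q$ of $K$ above $q$.

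\begin{lemma}\label{Lem2.1}
For each $j>30$ there is a prime $q\nmid pd$ with $\rho(q)=j$. Consequently, if $|n|>30$ and $u_n\mid u_k$ in $R$, then $n\mid k$.
\end{lemma}
\begin{proof}
Choose $\alpha,\beta$ with $\alpha^2=p^s\tau$ and $\alpha\beta=p^s$. The integer $(\alpha+\beta)^2=4p^s-P^3$ is prime to $\alpha\beta$, and $\alpha/\beta=\tau$ is not a root of unity. So $(\alpha,\beta)$ is a Lehmer pair, and the first assertion is the primitive divisor theorem of Bilu, Hanrot and Voutier \cite{BHV}. For the second, take $j=2|n|$.
\end{proof}

Let $M$ be a positive even integer, and let $f\in\Z[T]$ be a monic divisor of $T^M-1$ of even degree $2\delta>0$. For integers $\nu$ and $g>0$ prime to $M$, define
$$F(f,\nu)=\tau^{-\delta(\nu-1)}\frac{f(\tau^\nu)}{f(\tau)}\quad\text{and}\quad G(f,g)=p^{s\delta(g-1)}F(f,g).$$
We have $f(1/T)=\pm T^{-2\delta}f(T)$, and $f(T)\mid f(T^g)$. Hence $F(f,\nu)$ is a nonzero element of $\Z[1/p]$, we have $F(f,-\nu)=\pm F(f,\nu)$, and $F(f,g)\mid F(f,\nu)$ whenever $g\mid\nu$. Using $\ord_p\tau=-s$ and $|\tau|=1$, we see that $G(f,g)$ is an integer with
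\begin{equation}\label{2.4}
G(f,g)\equiv\eta^{\delta(g-1)}\pmod{p^s}\quad\text{and}\quad |G(f,g)|\ll_f p^{s\delta g}.
\end{equation}
Also,
\begin{equation}\label{2.5}
F(f,\nu)-1\in f(\tau)^{-1}(\tau^{\nu-1}-1)\OO.
\end{equation}
Every $f$ used later is either $T^2-1$ or has $f(1)$ squarefree. For such $f$ and $\ell\mid P$ we have $\ord_\ell f(\tau)\ls3/2$, and so
\begin{equation}\label{2.6}
\ord_\ell(F(f,\nu)-1)\gs\ord_\ell(\nu-1).
\end{equation}

\begin{lemma}\label{Lem2.2}
Let $B$ be sufficiently large in terms of $M$. Let $n\ne0$ be a multiple of $B!$, let $\nu\equiv\nu'\equiv1\pmod n$, and let $f,f'$ be divisors of $T^M-1$ as above.

{\rm (i)} We have $F(f,\nu)\equiv1$ and $u_n\equiv0$ modulo $d$, and also modulo every prime $q\ls B$ other than $p$.

{\rm (ii)} In $\Z[1/p]$, the number $F(f,\nu)$ is prime to $u_n$. It is prime to $F(f',\nu')$ if $\gcd(\nu,\nu')=1$, or if $\nu=\nu'$ and $f,f'$ have no common root.

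{\rm (iii)} If $M\mid k$ and $g=\gcd(\nu,k)$, then $F(f,g)$ is a greatest common divisor of $F(f,\nu)$ and $u_k$ in $\Z[1/p]$.
\end{lemma}
\begin{proof}
Let $\Sigma$ be the finite set of primes which are not coprime to $d(\tau^M-1)$ in $\OO$. Take $B\gs\max\{4,p,M\}$ larger than all elements of $\Sigma$, and so large that $qd(\tau^M-1)$ divides $\tau^{B!}-1$ for all $q\in\Sigma$. For the other primes $q\ls B$ with $q\ne p$, we have $\rho(q)\mid q^*-1\mid B!$. As $f(\tau)$ and $\tau^2-1$ divide $\tau^M-1$, part (i) follows from \eqref{2.5} and the definition of $u_n$.

Let $q\ne p$ be a prime factor of $F(f,\nu)$, and let $\mathfrak q$ lie above $q$. By (i) we have $q>B$, and so $\rho(q)\mid M\nu$ and $\rho(q)\nmid M$. Thus $\rho(q)$ divides neither $2n$ nor any $M\nu'$ with $\gcd(\nu,\nu')=1$. Since $T^M-1$ has simple roots modulo $\mathfrak q$, two coprime divisors of it cannot both vanish at $\tau^\nu$ modulo $\mathfrak q$. This proves (ii).

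The simplicity of the roots also gives $\ord_qF(f,\nu)=\ord_{\mathfrak q}(\tau^{M\nu}-1)$. As $\gcd(M\nu,2k)=Mg$, we get
$$\min\{\ord_qF(f,\nu),\ord_qu_k\}=\ord_{\mathfrak q}(\tau^{Mg}-1).$$
If the right side is zero, then $q\nmid F(f,g)$. Otherwise $\tau^g$ has the same order modulo $\mathfrak q$ as $\tau^\nu$. It is then a root of $f$ modulo $\mathfrak q$, and the right side equals $\ord_qF(f,g)$. Since $F(f,g)\mid F(f,\nu)$, this proves (iii).
\end{proof}

Four quadratic polynomials play a special role:
$$f_\circ=T^2-1,\qquad f_0=T^2+1,\qquad f_\pm=T^2\pm T+1.$$
For them, $F(f,g)$ equals $u_g$, $v_g/A$ and $(v_g\pm1)/(A\pm1)$ respectively. Put
$$\kappa=-\frac{A+1}{A-1}\in\Z_P\quad\text{and}\quad\phi(U)=1+\kappa(U-1).$$
Then for every $g>0$ prime to $6$ we have
\begin{equation}\label{2.7}
U(g):=\frac{G(f_+,g)}{G(f_0,g)}\equiv1\pmod P\quad\text{and}\quad\frac{G(f_-,g)}{G(f_0,g)}=\phi(U(g)).
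\end{equation}
The congruence follows from \eqref{2.2}, and the equality from $(v_g+1)+(v_g-1)=2v_g$.

By \eqref{2.4}--\eqref{2.6}, we may fix a positive multiple $C_1$ of $6dp(p-1)\prod_{\ell\mid P}(\ell-1)$ such that, for each of these four polynomials $f$,
\begin{equation}\label{2.8}
g\equiv1\pmod{C_1}\ \Longrightarrow\ G(f,g)\equiv1\pmod{p^2d}\ \text{ and }\ G(f,g)\in1+C_1\Z_P.
\end{equation}
We set $C=p^2P^3C_1$.

\begin{lemma}\label{Lem2.3}
Let $g$ run over the primes congruent to $1$ modulo $C_1$, with finitely many of them omitted. Then the closure of the set of values $G(f_\circ,g)$ in $\Z_P$ is $1+C_1\Z_P$, and the closure of the set of values $U(g)$ contains $1+C\Z_P$.
\end{lemma}
\begin{proof}
Let $g,g'$ be positive integers congruent to $1$ modulo $C_1$, and let $\ell\mid P$. We have $\ord_\ell(p^{s(g-g')}-1)\gs\ord_\ell(g-g')+1$. Together with \eqref{2.2} and \eqref{2.3}, this gives
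\begin{align*}
\ord_\ell(G(f_\circ,g)-G(f_\circ,g'))&=\ord_\ell(g-g'),\\
\ord_\ell(U(g)-U(g'))&=\ord_\ell(g-g')+3-\ord_\ell(A+1).
\end{align*}
Both functions take the value $1$ at $g=1$. An isometry of a compact metric space into itself is onto. So they extend to continuous maps from $1+C_1\Z_\ell$ onto $1+C_1\Z_\ell$ and onto $1+\ell^3(A+1)^{-1}C_1\Z_\ell$ respectively. Now apply the Chinese Remainder Theorem and Dirichlet's theorem.
\end{proof}

For a prime power $m$, let $\mathcal P_m$ be the set of primes $q\nmid pd$ such that $m\mid q^*-1$ and $\tau$ is an $m$-th power in $\mathcal T_q$.

\begin{lemma}\label{Lem2.4}
Up to finitely many primes, $\mathcal P_m$ is defined by a Frobenius condition in a finite Galois extension of $\Q$. Its density among the primes of any reduced residue class is at most $6s/m$.
\end{lemma}
\begin{proof}
Take a cyclotomic field $K'$ containing $K$ and the roots of unity whose order is $m$ or the modulus of the class. Let $\alpha^m=\tau$. Then $K'(\alpha)$ is Galois over $\Q$. If $m'=[K'(\alpha):K']$ and $j=m/m'$, then $\tau$ is a $j$-th power in $K'$, and so $T^j-\tau$ has abelian Galois group over $K$. By Schinzel's theorem \cite[Theorem 2]{Sch}, this implies that $\tau^w$ is a $j$-th power in $K$, where $w\ls6$ is the number of $j$-th roots of unity in $K$. Taking $\ord_p$ gives $j\ls6s$.

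Let $q$ be a large prime with $m\mid q^*-1$. It lies in $\mathcal P_m$ exactly when $\tau^{(q^*-1)/m}=1$ in $\mathcal T_q$, that is, when its Frobenius automorphism sends $\alpha$ to $\alpha^{\chi(q)}$. Among the $m'$ extensions of a given automorphism of $K'$, at most one does so. Chebotarev's theorem now gives the bound $1/m'\ls6s/m$.
\end{proof}

\section{Two auxiliary theorems}

We use the following form of the Green--Tao--Ziegler theorem \cite{GT10,GT12,GTZ}. Let $\psi_1,\ldots,\psi_J$ be integer polynomials of degree one on $\Z^r$, with pairwise nonproportional linear parts. Let $\Omega$ be a compact convex body on which these linear parts are positive. Put $\Lambda'(t)=\log t$ if $t$ is prime, and $\Lambda'(t)=0$ otherwise. Then, as $H\to\infty$, the mean of $\prod_j\Lambda'(\psi_j)$ over $H\Omega\cap\Z^r$ tends to $\prod_q\beta_q$. Here $\beta_q$ is $(q/(q-1))^J$ times the proportion of points modulo the prime $q$ at which no $\psi_j$ vanishes.

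\begin{theorem}\label{Th3.1}
Let $\psi_1,\ldots,\psi_J\in\Z[x,y]$ have degree one and pairwise nonproportional linear parts, and suppose that no prime divides all values of their product. Let $\mathcal P$ be a set of primes whose density among the primes of each reduced residue class exists and is at most $1/(2J^2)$. Then there are points of $\Z^2$ at which $|\psi_1|,\ldots,|\psi_J|$ are distinct and arbitrarily large primes outside $\mathcal P$.
\end{theorem}
\begin{proof}
After changing signs, choose a closed disc $\Omega$ on which the linear parts are positive and take pairwise different values. Let $W$ be the product of the primes up to a large number $w$. Substitute $(Wx+x_0,Wy+y_0)$ for $(x,y)$, where all $\psi_j(x_0,y_0)$ are prime to $W$. Put $\theta=\Lambda'\prod_{q\ls w}(1-1/q)$. Below, $o(1)$ refers to letting first $H$ and then $w$ tend to infinity.

Let $n_H$ be the number of lattice points in $H\Omega$. For $q>w$ the linear parts are pairwise independent modulo $q$, and so $\beta_q=1+O(q^{-2})$. Therefore
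\begin{equation}\label{3.1}
\sum_{H\Omega\cap\Z^2}\prod_i\theta(\psi_i)=(1+o(1))n_H.
\end{equation}
Fix $j$. The lattice points of $H\Omega$ lie on $a_H$ consecutive lattice lines $\psi_j=t$, with at most $b_H$ points on each line, where $a_Hb_H=(4/\pi+o(1))n_H$. Let $r(t)$ be the sum of $\prod_{i\ne j}\theta(\psi_i)$ over the points on the line $\psi_j=t$. The values $t$ form a segment of a reduced residue class whose modulus has the same prime factors as $W$. Hence
$$\sum_{t\in\mathcal P}\theta(t)\ls\Big(\frac1{2J^2}+o(1)\Big)a_H.$$
The sum $\sum_t\theta(t)r(t)^2$ runs over pairs of lattice points on a common line. It involves $2J-1$ forms in three variables with pairwise nonproportional linear parts. As in \eqref{3.1}, it is asymptotic to the number of such pairs, which is at most $n_Hb_H$. By the Cauchy--Schwarz inequality,
$$\sum_{t\in\mathcal P}\theta(t)r(t)\ls\Big(\frac{\sqrt{2/\pi}}J+o(1)\Big)n_H.$$
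Sum over $j$ and compare with \eqref{3.1}. Since $2/\pi<1$, the theorem follows.
\end{proof}

\begin{theorem}\label{Th3.2}
Let $V\subseteq\mathbb A^m$ be a closed subvariety over $\Q$ of dimension at most $r$. One can compute a polynomial in $r+1$ variables with integer coefficients which has a zero in $R^{r+1}$ if and only if $V$ has a point in $R^m$.
\end{theorem}
\begin{proof}
By Noether normalization, there are linear forms $z=(z_1,\ldots,z_r)$ in $x=(x_1,\ldots,x_m)$ with integer coefficients, and an integer $c\gs1$, such that each $cx_i$ is integral over $\Z[z]$ on $V$. So a rational point $x\in V$ with $z(x)\in R^r$ satisfies $cx\in R^m$.

Using norm forms of finite fields and the Chinese Remainder Theorem, choose a nonconstant form $\psi\in\Z[x]$ with no nontrivial zero modulo any prime factor of $c$. For $x\in c^{-1}R^m$ we then have
\begin{equation}\label{3.2}
\psi(x)\in R\iff x\in R^m.
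\end{equation}
Likewise choose a form $\psi_0$ of degree $r+1$ in $r+1$ variables with no nontrivial zero modulo any prime of $S$, and put
$$\theta(z)=\psi_0(1,z)^2+N(1+z_1^{2r+2}+\cdots+z_r^{2r+2}).$$
Let $H$ denote the absolute multiplicative Weil height. Comparing absolute values at infinity and at the primes of $S$, we get $H(\theta(z))\gs2H(1:z)$ for all $z\in R^r$.

Let $x\ne x'$ be two algebraic points of $V$ above the same $z\in R^r$. Their coordinates are roots of fixed monic polynomials over $\Q[z]$. Hence there is a computable integer $j$, independent of $z$, such that all roots of the nonzero polynomial
$$\psi(x)-\psi(x')+c\sum_{i=1}^m(x_i-x_i')T^i$$
have height less than $(2H(1:z))^j$. In particular $\theta(z)^j$ is not a root. So the function
$$w(x)=\psi(x)+c\sum_{i=1}^mx_i\,\theta(z(x))^{ij}$$
is injective on the fibre of $V$ above each point of $R^r$.

The map $(z,w):V\to\mathbb A^{r+1}$ is finite, so its image is closed, and we can compute integer polynomials defining it. Take the sum of their squares. A point of $V$ in $R^m$ gives a zero of this sum in $R^{r+1}$. Conversely, a zero in $R^{r+1}$ has exactly one preimage $x$, which is therefore rational. Then $cx\in R^m$ and $w(x)\in R$, so $\psi(x)\in R$. By \eqref{3.2} we get $x\in R^m$.
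\end{proof}

\section{Coding an equation by monomials}

By a {\it $\phi$-system} we mean a finite set of equations of the forms $U_iU_j=U_l$ and $U_j=\phi(U_i)$.

\begin{lemma}\label{Lem4.1}
Given $Q\in\Z[t_0,\ldots,t_m]$ without constant term, one can construct a $\phi$-system in $U_0,\ldots,U_m$ and further unknowns, with the following properties.

{\rm (i)} For each zero $(t_0,\ldots,t_m)$ of $Q$ with coordinates in $C\Z_P$, the system has a solution in $1+C\Z_P$ with $U_i=1+t_i$ for $0\ls i\ls m$.

{\rm (ii)} If $\ell\mid P$ and some units $U_i$ of $\Z_\ell$ satisfy the system modulo $\ell^\mu$, then
$$\kappa(1-\kappa)Q(U_0-1,\ldots,U_m-1)\equiv0\pmod{\ell^\mu}.$$
\end{lemma}
\begin{proof}
By naming the intermediate values, write $Q=0$ as a system of equations $t_i+t_j=t_l$ and $t_it_j=t_l$. No constants are needed. Put $U_i=1+t_i$. The equation $t_it_j=t_l$ says that $U_iU_j=1+(t_i+t_j+t_l)$, so it is enough to express $U_i+U_j=U_l+1$.

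With auxiliary unknowns, a $\phi$-system can express the unit $1$ (by $UU=U$), quotients, and hence the operation
$$U*V=V\phi(U/V)=\kappa U+(1-\kappa)V.$$
Since
$$(1*U)*(V*1)=\kappa^2+(1-\kappa)^2+\kappa(1-\kappa)(U+V),$$
the equation $(1*U_i)*(U_j*1)=(1*U_l)*(1*1)$ says that
$\kappa(1-\kappa)(U_i+U_j-U_l-1)=0$. All the operations used preserve $1+C\Z_P$, which gives (i). In (ii), all the equations in the $t_i$ hold modulo the ideal $\{x\in\Z_\ell:\ell^\mu\mid\kappa(1-\kappa)x\}$, and hence so does $Q=0$.
\end{proof}

Now let $Q_0\in\Z[z_1,\ldots,z_m]$ be given. Replace it by $Q_0^2+\sum_j(z_j'-z_j^{C^2})^2$, with new variables $z_j'$, and rename the variables. We may thus assume that every zero of $Q_0$ with coordinates in $C^{-2}\Z$ is integral. Define $Q\in\Z[t_1,\ldots,t_{3m}]$ by
\begin{equation}\label{4.1}
Q=C^{2\deg Q_0}\,Q_0\Big(\frac{t_1+t_2-2t_3}{C^2},\ldots,\frac{t_{3m-2}+t_{3m-1}-2t_{3m}}{C^2}\Big).
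\end{equation}
Fix a power $\gamma_0>1$ of $p$ lying in $1+C\Z_P$. Apply Lemma \ref{Lem4.1} to $t_0Q$, and let $U_0,\ldots,U_{m'}$ be the unknowns of the resulting $\phi$-system.

Introduce symbols $y_1,\ldots,y_{3m}$, and $y_{i+},y_{i0},y_{i-}$ for $0\ls i\ls m'$. In the $\phi$-system replace $\phi(U_i)$ by $y_{i-}/y_{i0}$, and add the equations
\begin{equation}\label{4.2}
U_0=\gamma_0\quad\text{and}\quad U_i=y_i\quad(1\ls i\ls3m).
\end{equation}
Then replace each $U_i$ by $y_{i+}/y_{i0}$. Each equation now says that a Laurent monomial in the symbols equals $1$ or $\gamma_0$. Replace each factor $y^{-1}$ by a new symbol $y'$, adding the equation $yy'=1$. Replace each factor $y$ by a new symbol $y''$, adding $yy'=1$ and $y'y''=1$ with another new symbol $y'$. We call the new symbols, and their indices, {\it free}. The result is an equivalent system
\begin{equation}\label{4.3}
\prod_{t\in E}y_t=\gamma_E\qquad(E\in\mathcal E),
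\end{equation}
where the sets $E$ are distinct and $\gamma_E\in\{1,\gamma_0\}$. We include $\emptyset$ in $\mathcal E$, with $\gamma_\emptyset=1$.

Let $I$ consist of the indices of all the symbols and two further indices $\flat$ and $\sharp$. Choose distinct primes $b_1,\ldots,b_{3m}>324s$ not dividing $C$, and a power $D$ of $2$ with
\begin{equation}\label{4.4}
D\gs2|S|\,C\max_ib_i\cdot\deg Q.
\end{equation}
We divide $I$ into {\it blocks} and attach a polynomial $f_t$ to each $t\in I$, as follows.
\begin{itemize}
\item Block $0$ is $\{1,\ldots,3m,\flat,\sharp\}$, with
$$f_i=\frac{T^{b_iC}-1}{T^C-1},\qquad f_\flat=T^{2D}+1,\qquad f_\sharp=T^{2D}-T^D+1.$$
\item Each triple $\{i+,i0,i-\}$ is a block, with polynomials $f_+,f_0,f_-$.
\item Each free index forms a block by itself, with polynomial $f_\circ$.
\end{itemize}
Number the blocks $0,1,2,\ldots$. Two polynomials in the same block have no common root. Fix an even $M$ such that every $f_t$ divides $T^M-1$.

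\section{Working with linear forms}

We keep the data of Section 4, and choose some more constants. Let
$$\mathcal C=\{jd\,(2|S|)!:1\ls j\ls2|S|\}\quad\text{and}\quad J=(|\mathcal E|+3)|\mathcal C|.$$
Let $c_1$ be the maximum of $\ord_q(c-c')$ for $q\in S$ and distinct $c,c'\in\mathcal C$. The closure of $\{P^j:j\in\N\}$ in $\Z_p^\times$ is an open subgroup, and we fix a prime $r\notin S$ lying in it. Put $e_0=e_1+2$, and choose $e>e_0$ so large that, by Lemma \ref{Lem2.4}, the set
$$\mathcal P=\bigcup_{q\in S}\mathcal P_{q^{e-e_0}}$$
satisfies the hypothesis of Theorem \ref{Th3.1} for $J$ forms. Finally, let $B$ be sufficiently large in terms of everything chosen so far. All the lower bounds on $B$ that we use are computable, and the constants implied by $\ll$ do not depend on $B$.

For $\sigma\in\{p,P\}$, let $\Theta_\sigma\in\Z[T]$ be the product of the minimal polynomials of $2\cos(2\pi/j)$, over all positive $j$ with $\sigma^{e_0}\mid j$ and $j\mid\sigma^e$. For $k\in\Z$ we have $\Theta_\sigma(v_k)\ne0$. A prime $q\notin S$ divides $\Theta_\sigma(v_k)$ if and only if $q\nmid d$ and the order of $\tau^k$ in $\mathcal T_q$ is one of these $j$. (If $q\mid d$, then $\tau\equiv\pm1$ modulo the prime above $q$.) In particular, $\Theta_p(v_k)$ and $\Theta_P(v_k)$ are coprime in $R$, and for $n\ne0$,
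\begin{equation}\label{5.1}
n\mid k,\ \ q\notin S,\ \ q\mid\Theta_\sigma(v_k)\ \Longrightarrow\ q\equiv\pm1\pmod{\sigma^{e_0}n_\sigma}.
\end{equation}

From now on $n$ is an integer with
\begin{equation}\label{5.2}
n\equiv B!\pmod{rB!},
\end{equation}
so $n\ne0$. To the block numbered $j$ we attach $\nu_j=(j+1)P^{e+1}n+1$. These integers are pairwise coprime and have no prime factor up to $B$. For $t$ in block $j$, and for $E\subseteq I$, put
$$F_t=F(f_t,\nu_j),\qquad F_E=\prod_{t\in E}F_t,\qquad W=F_I.$$
By Lemma \ref{Lem2.2}, the numbers $u_n$ and $F_t$ $(t\in I)$ are pairwise coprime in $\Z[1/p]$.

For $c\in\mathcal C$ put $\Lambda_c=Y+cWX$. We use linear forms in $X,Y$ of the shape
\begin{equation}\label{5.3}
L=\alpha\Lambda_c+u_n^{2-2\ve}F_{I\setminus E}X,\quad\text{where}\ \ \alpha=\beta u_n^2W^2+\gamma u_n^\ve F_E.
\end{equation}
Let $\beta_\flat=p^{sD}(v_D-1)$ and $\beta_\sharp=p^{sD}v_D$, which are integers prime to $p$. For each $c\in\mathcal C$ we take the forms with the following data, each with a {\it type} $\sigma$:
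$$\begin{array}{l|ccccc}
&E&\beta&\gamma&\ve&\sigma\\\hline
L_E\ \ (E\in\mathcal E)&E&-\beta_\flat&\gamma_E&0&P\\
L_\flat&\{\flat\}&\beta_\flat&p&0&p\\
L_\sharp&\{\sharp\}&\beta_\sharp v_n&p&0&p\\
L_*&\{\flat\}&r\beta_\flat&p&1&p
\end{array}$$
This makes $J$ forms in all. Also put
$$\Xi_t(X,Y)=\begin{cases}u_k(X-Y)&\text{if}\ t\in\{1,\ldots,3m\},\\X-u_kY&\text{for the other}\ t\in I.\end{cases}$$
Our system consists of the following divisibilities in $R$:
\begin{gather}
u_n\mid u_k,\label{5.4}\\
F_t\mid\Xi_t(X,Y)\quad\text{for all}\ t\in I,\label{5.5}\\
L(X,Y)\mid F_E\,\Theta_\sigma(v_k)\quad\text{for each of the $J$ forms}\ L.\label{5.6}
\end{gather}

\begin{lemma}\label{Lem5.1}
Let $q\in S$ and $X,Y\in\Z_q$, and suppose that $\ord_q\Lambda_c\ls c_1$. Let $L$ be one of the forms belonging to $c$.

{\rm (i)} If $q=p$, then $L\in\beta u_n^2W^2\Lambda_c(1+p^{|n|}\Z_p)$.

{\rm (ii)} If $q\mid P$ and $\ve=0$, then $L\in\gamma\Lambda_c(1+q^{e+1}n\Z_q)$.
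\end{lemma}
\begin{proof}
The numbers $\beta$, $u_n$ and $F_t$ have nonpositive $p$-adic order, and $\ord_pW\ls-3|n|$ by \eqref{2.4}. So the other two terms of $L$, divided by $\beta u_n^2W^2\Lambda_c$, have order at least $3|n|-c_1\gs|n|$. This proves (i). For $q\mid P$ we have $F_t\in1+q^{e+1}n\Z_q$ by \eqref{2.6}, while $\ord_q(u_n^2/\Lambda_c)\gs2\ord_qn-c_1\gs\ord_qn+e+1$. This proves (ii).
\end{proof}

Let $g>0$ be prime to $M$, and put $G_\flat=G(f_\flat,g)$ and $G_\sharp=G(f_\sharp,g)$. Then $\beta_\sharp G_\flat=p^{sDg}v_{Dg}$ and $\beta_\flat G_\sharp=p^{sDg}(v_{Dg}-1)$. Thus, in the situation of Lemma \ref{Lem5.1}(i),
\begin{equation}\label{5.7}
p^{s|n|}\frac{L_\sharp/G_\sharp}{L_\flat/G_\flat}\equiv\frac{\eta^{|n|}}{1-v_{Dg}^{-1}}\quad\text{and}\quad\frac{L_*}{L_\flat}\equiv r\pmod{p^{|n|}}.
\end{equation}
Whenever numbers $G_t$ $(t\in I)$ have been defined, we write $G_E=\prod_{t\in E}G_t$.

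\begin{theorem}\label{Th5.2}
If $Q_0$ has an integral zero, then there are integers $n,k$ with $n\mid k$, and coprime integers $X,Y$, satisfying \eqref{5.2} and \eqref{5.4}--\eqref{5.6}.
\end{theorem}
\begin{proof}
Let $(z_1,\ldots,z_m)$ be an integral zero of $Q_0$.

\smallskip
{\it Step 1. Coding the zero by primes.} We find integers $G_1,\ldots,G_{3m}$ such that
$$G_{3j-2}+G_{3j-1}-2G_{3j}=C^2z_j,\qquad G_i\equiv1+C\pmod{C^2},$$
each $(G_i-1)/(b_iC)$ is an integer with no prime factor up to $B$, and each $q_i=|G_i|$ is a prime larger than $B$ and outside $\mathcal P_{b_i}$.

Consider one triple, and a prime $q\ls B$ with $q\nmid C$. Then $q\gs5$. If $q=b_i$ with $i$ in the triple, prescribe $G_i\equiv1+q\pmod{q^2}$. Otherwise prescribe that one member of the triple is $2$ modulo $q$. The other two members then determine each other modulo $q$. We can keep both away from $0$ and $1$, since this excludes at most four residues. Now apply Theorem \ref{Th3.1} to the three resulting polynomials in two variables. The union of the three sets $\mathcal P_{b_i}$ has density at most $1/18$ in each reduced class, so the required $G_i$ exist. As $G_i\equiv1\pmod d$, we have $G_i=q_i^*$. Note that $Q(G_1-1,\ldots,G_{3m}-1)=0$.

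\smallskip
{\it Step 2. Choosing the remaining $G_t$.} Take a positive integer $g_0\equiv1\pmod{B!}$ divisible by all $(G_i-1)/(b_iC)$, and so large that
$$\lambda:=sDg_0-e_1\gs\ord_p(B!).$$
Put $G_\flat=G(f_\flat,g_0)$ and $G_\sharp=G(f_\sharp,g_0)$. By \eqref{2.4}, \eqref{2.6} and Lemma \ref{Lem2.2}(i), both are congruent to $1$ modulo $p^2d$ and modulo $(B!)_P$. By the choice of $r$, there is a power $Z$ of $P$ with
$$(B!)_P\mid Z\quad\text{and}\quad Z\equiv r\pmod{p^{\lambda+e+1}}.$$

By Lemma \ref{Lem4.1}(i), the $\phi$-system has a solution in $1+C\Z_P$ with $U_0=\gamma_0$ and $U_i=G_i$ for $1\ls i\ls3m$. For each block $j\ne0$ we choose a prime $g_j\equiv1\pmod{C_1}$, and put $G_t=G(f_t,g_j)$ for $t$ in that block. For the block $\{i+,i0,i-\}$ we use Lemma \ref{Lem2.3} to make $U(g_j)$ close to $U_i$. By \eqref{2.8}, the values then required of the free symbols lie in $1+C_1\Z_P$, so Lemma \ref{Lem2.3} lets us approximate them too. In view of \eqref{2.7}, we obtain
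\begin{equation}\label{5.8}
G_E\equiv\gamma_E\pmod{P^{e+1}Z}\qquad(E\in\mathcal E).
\end{equation}
We take these primes $g_j$ distinct and larger than $Bg_0q_1\cdots q_{3m}$. Every $G_t$ $(t\in I)$ is congruent to $1$ modulo $p^2d$.

\smallskip
{\it Step 3. Choosing $n$.} Take $n>\lambda+e+1$ satisfying \eqref{5.2} and
\begin{gather*}
\eta^n\equiv1-v_{Dg_0}^{-1}\pmod{p^{\lambda+e+1}},\qquad u_n\equiv Z\pmod{(B!)_PZ},\\
\nu_0\equiv g_0\pmod{g_0q_1\cdots q_{3m}},\qquad g_j\mid\nu_j\quad(j\ne0).
\end{gather*}
We have $\ord_p(v_{Dg_0}^{-1})=\lambda+e_1$. So, by \eqref{2.1}, the first condition prescribes a class of $n$ modulo a power of $p$, in which $\ord_pn=\lambda$. By \eqref{2.2} and \eqref{2.3}, the map $n\mapsto u_n$ on even integers is an $\ell$-adic isometry for each $\ell\mid P$. So the second condition prescribes a class modulo $(B!)_PZ$, in which $n_P=Z$. The other conditions prescribe classes modulo pairwise coprime numbers having no prime factor up to $B$. Hence such an $n$ exists.

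Put $k_0=n\prod_jg_j$, so that $\gcd(\nu_j,k_0)=g_j$ for all $j$. For $t\notin\{1,\ldots,3m\}$, Lemma \ref{Lem2.2}(iii) shows that $G_t$ is a greatest common divisor of $F_t$ and $u_{k_0}$. For $1\ls i\ls3m$, we have $b_i\mid\rho(q_i)$ because $q_i\notin\mathcal P_{b_i}$, and $\rho(q_i)\mid b_iCg_0$. Thus $\tau^{\nu_0}$ is a root of $f_i$ modulo $q_i$. As $q_i\nmid\nu_0/g_0$, the numbers $\tau^{M\nu_0}-1$ and $\tau^{Mg_0}-1$ have the same order at a prime above $q_i$. Therefore
\begin{equation}\label{5.9}
1\ls\ord_{q_i}F_i\ls\ord_{q_i}u_{k_0}.
\end{equation}
In particular, $G_t\mid F_t$ for all $t\in I$.

\smallskip
{\it Step 4. Local conditions on $(X,Y)$.} Put $w=\ord_p(u_n^2W^2)$, and normalize each form $L$ by setting
$$\psi_L=\frac{L}{p^{w+\ord_p\beta}Z^\ve G_E}.$$
Here $p^{\ord_p\beta}$ is $1$ or $p^{-sn}$, and so it is congruent to $1$ modulo $d$ and modulo $(B!)_P$. For each prime $q$ in the four cases below, we specify a point $(X,Y)\in\Z_q^2$ at which all $\psi_L$ are units.

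(a) $q=p$. Take $X=0$, and a unit $Y$ with $\psi_{L_\flat}\equiv1+p^{\lambda+e}\pmod{p^{\lambda+e+1}}$. By \eqref{5.7} and the choices of $n$ and $Z$, we have $\ord_p(\psi_L-1)=\lambda+e$ for all forms of type $p$. For forms of type $P$, Lemma \ref{Lem5.1}(i) gives $\psi_L\equiv-1\pmod{p^2}$, and so $\ord_p(\psi_L-1)\ls\lambda$.

(b) $q\mid P$. Take $X=0$ and $Y=p^w(1+P^eZ)$. By Lemma \ref{Lem5.1}(ii) and \eqref{5.8}, we have $\ord_q(\psi_L-1)=\ord_qZ+e$ for all forms of type $P$. For forms of type $p$ we have $\psi_L\equiv p$ modulo $q^{\ord_q(B!)}$, where for $L_*$ we use the condition on $u_n$ in Step 3. So for these forms $\ord_q(\psi_L-1)=\ord_q(p-1)\ls\ord_qZ$.

(c) $q\ls B$ and $q\notin S$. By Lemma \ref{Lem2.2}(i), we have $L_*\equiv X$, and $L\equiv\gamma(Y+cX)$ for the other forms, both modulo $q$ and modulo $q^{\ord_qd}$. If $q\mid d\,(2|S|)!$, take $X=p^{w+1}Z$ and $Y=p^w$. Then $\psi_L\equiv\gamma\pmod{q^{\ord_qd}}$ for every $L$. Otherwise $q>|\mathcal C|$, and we take $X=1$ and any $Y$ with $q\nmid Y+c$ for all $c\in\mathcal C$.

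(d) $q>B$ and $q\mid W\prod_j\nu_j$. We first choose $h\in\Z_q$ so that all $\psi_L(h,1)$ are units.

If $q\nmid W$, then no $L$ vanishes identically modulo $q$. Indeed, in \eqref{5.3} the coefficient $u_n^{2-2\ve}F_{I\setminus E}$ is a unit unless $q\mid u_n$ and $\ve=0$, and in that case $\alpha$ is a unit. As $q>J$, a suitable $h$ exists.

Otherwise $q\mid F_t$ for exactly one $t$. Put $a=\ord_qF_t$. If $t\in\{1,\ldots,3m\}$ and $q\ne q_t$, take $h=1$. If $t\in\{1,\ldots,3m\}$ and $q=q_t$, take $h=q$ when $a>1$, and $h=0$ when $a=1$. For the other $t$, take $h=u_{k_0}$ when $\ord_qu_{k_0}<a$, and $h=0$ otherwise. In every case, using \eqref{5.9}, we have
\begin{equation}\label{5.10}
q^a\mid\Xi_t(h,1)\quad\text{for}\ k=k_0.
\end{equation}
Moreover $\ord_qh\ne a$ and $\min\{\ord_qh,a\}=\ord_qG_t$. Now $\Lambda_c(h,1)$ is a unit. If $t\in E$, the two terms of $L(h,1)$ in \eqref{5.3} have orders $a$ and $\ord_qh$. If $t\notin E$, the first term is a unit and the second is divisible by $q$. So all $\psi_L(h,1)$ are units.

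Having chosen $h$, take $X=hY$, where $Y$ is a unit such that no $\psi_L(X,Y)$ is congruent to $1$ modulo $q$. This is possible since $q>J+1$.

\smallskip
{\it Step 5. Choosing $X,Y$ and $k$.} The properties obtained in (a)--(d) persist near the specified points. So they all hold on some coset of a sublattice of finite index in $\Z^2$. On this coset the $\psi_L$ become integer polynomials of degree one. Their product has no fixed prime divisor: for the primes not listed in Step 4, use the argument given in (d) for $q\nmid W$.

The forms are pairwise nonproportional. Indeed,
$$L/\alpha=Y+(cW+\theta)X,\quad\text{where}\ \ \theta=u_n^{2-2\ve}F_{I\setminus E}/\alpha.$$
We have $\ord_p\theta>0$, while $\ord_p((c-c')W)<0$ for $c\ne c'$. So proportional forms have the same $c$ and the same $\theta$. By Lemma \ref{Lem2.1}, each $F_t$ has a prime factor other than $p$. The order of $\theta$ at that prime is negative if $t\in E$ and positive if $t\notin E$. Thus $\theta$ determines $E$. Finally, $L_\flat$ and $L_*$ are distinguished by the sign of $\ord_\ell\theta$ for $\ell\mid P$.

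By Theorem \ref{Th3.1}, there is a point $(X,Y)$ of the coset at which the numbers $q_L=|\psi_L|$ are distinct primes, larger than $B$ and outside $\mathcal P$. The integer $Y$ is prime to $N$, and the values of $L_\emptyset$ for two different $c$ are coprime in $R$. So $\gcd(X,Y)=1$. By (b) and (c), each $\psi_L$ is congruent modulo $d$ to the power $\gamma$ of $p$. Hence $\chi(\psi_L)=1$, and $\psi_L=q_L^*$.

By (d), the numbers $q_L^*-1$ are prime to all $\nu_j$. So there is an integer $k_1\equiv1\pmod{N\prod_j\nu_j}$ which is divisible by the prime-to-$N$ part of every $q_L^*-1$. Put $k=k_0k_1$. Then $n\mid k$, which gives \eqref{5.4}. Since $k\equiv k_0\pmod{M\nu_j}$ for all $j$, we have $u_k\equiv u_{k_0}$ modulo every $F_t$. So \eqref{5.5} follows from \eqref{5.10}.

It remains to check \eqref{5.6}. We have $k_p=p^\lambda$ and $k_P=Z$. Let $L$ have type $\sigma$. By (a), (b) and the choice of $k_1$, the $k$-th powers in $\mathcal T_{q_L}$ form a group of order exactly $\sigma^e$. Since $q_L\notin\mathcal P$, the order of $\tau^k$ in this group is divisible by $\sigma^{e_0}$. Hence $q_L\mid\Theta_\sigma(v_k)$. As $L(X,Y)$ is $G_Eq_L$ times a unit of $R$, and $G_E\mid F_E$, we obtain \eqref{5.6}.
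\end{proof}

\begin{theorem}\label{Th5.3}
Suppose that integers $n,k$ and coprime integers $X,Y$ satisfy \eqref{5.2} and \eqref{5.4}--\eqref{5.6}. Then $Q_0$ has an integral zero.
\end{theorem}
\begin{proof}
By \eqref{5.4} and Lemma \ref{Lem2.1} we have $n\mid k$. Put $g_j=\gcd(\nu_j,k)$ and $g=g_0$.

\smallskip
{\it Step 1. The greatest common divisors.} Let $t\notin\{1,\ldots,3m\}$ lie in block $j$, and put $G_t=G(f_t,g_j)$. By \eqref{5.5} we have $X\equiv u_kY\pmod{F_t}$, and so $Y$ is prime to $F_t$. By Lemma \ref{Lem2.2}(iii), $G_t$ generates the ideal $(X,F_t)$ of $R$.

For $1\ls i\ls3m$, let $G_i$ be the positive integer prime to $N$ which generates $(X,F_i)$. It is prime to $X-Y$, so it divides $u_k$ by \eqref{5.5}. Hence it divides $G(f_i,g)$, and \eqref{2.4} gives
\begin{equation}\label{5.11}
G_i\ll p^{sb_iCg/2}\qquad(1\ls i\ls3m).
\end{equation}
All the $G_t$ are integers prime to $N$.

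Modulo $F_E$, the value $L(X,Y)$ is a unit times $X$. So $G_E$ generates the ideal $(L,F_E)$, and \eqref{5.6} implies that $L\ne0$ and that $L/G_E$ divides $\Theta_\sigma(v_k)$ in $R$. By \eqref{5.1}, we have the following principle.
\begin{equation}\label{5.12}
\begin{minipage}{0.82\textwidth}
Let $L,L'$ have the same type $\sigma$, with sets $E,E'$. If $\epsilon\in R^\times$ and $\epsilon(L/G_E)/(L'/G_{E'})$ is a unit at every prime of $S$, then this number is congruent to $\pm1$ modulo $\sigma^{e_0}n_\sigma$.
\end{minipage}
\end{equation}

\smallskip
{\it Step 2. Choosing $c$.} For $c\ne c'$ we have
$$\Lambda_c-\Lambda_{c'}=(c-c')WX\quad\text{and}\quad c\Lambda_{c'}-c'\Lambda_c=(c-c')Y.$$
Also $\ord_qW\ls0$ for $q\in S$. So for each $q\in S$, at most one $c$ has $\ord_q\Lambda_c>c_1$. The two forms $L_*$ belonging to $c$ and $c'$ have determinant $\pm(c-c')\alpha^2W$, and $\ord_\ell\alpha=\ord_\ell n$ for $\ell\mid P$. So for each $\ell\mid P$, at most one $c$ has $\ord_\ell L_*>2\ord_\ell n+c_1$. As $|\mathcal C|=2|S|$, we may fix $c\in\mathcal C$ with
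$$\ord_q\Lambda_c\ls c_1\ \ (q\in S)\quad\text{and}\quad\ord_\ell L_*\ls2\ord_\ell n+c_1\ \ (\ell\mid P).$$
From now on we use only the forms belonging to this $c$. Lemma \ref{Lem5.1} and \eqref{5.7} apply to them.

\smallskip
{\it Step 3. Bounding $g$.} Put $\lambda=\ord_pn$, and note that $|n|\gs\lambda+e_0$. The first quotient in \eqref{5.7} is a unit at every prime of $S$, and it is congruent to $1$ modulo $p^2$. By \eqref{5.12},
$$\eta^{|n|}\equiv1-v_{Dg}^{-1}\pmod{p^{\lambda+e_1+2}}.$$
Subtract $1$ from both sides and compare orders. By \eqref{2.1}, we get
\begin{equation}\label{5.13}
sDg=\lambda+e_1.
\end{equation}

Let $Z=\prod_{\ell\mid P}\ell^{\ord_\ell(L_*/L_\flat)}$. By Step 2, $P^{c_1}Z$ is an integer and $Z\ls P^{c_1}n_P^2$. Apply \eqref{5.12} to $Z^{-1}L_*/L_\flat$. With \eqref{5.7}, this gives $Z\equiv\pm r\pmod{p^\lambda}$. But $Z\ne\pm r$, because $r\notin S$. So $p^\lambda\ls P^{c_1}(Z+r)$, and \eqref{5.13} yields $p^{sDg}\ll n_P^2$. Let $\ell^\mu$ be the largest prime power dividing $n_P$. Then
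\begin{equation}\label{5.14}
p^{sDg}\ll\ell^{2|S|\mu}.
\end{equation}

\smallskip
{\it Step 4. Recovering the equation.} For $E\in\mathcal E$, Lemma \ref{Lem5.1} shows that $L_E/L_\emptyset$ is a unit at every prime of $S$ and is congruent to $\gamma_E$ modulo $\ell^\mu$. So \eqref{5.12} gives
$$G_E\equiv\pm\gamma_E\pmod{\ell^\mu}.$$
Thus $y_t=G_t$ satisfies \eqref{4.3} up to signs, modulo $\ell^\mu$. Put $U_i=G_{i+}/G_{i0}$. By \eqref{2.7}, we have $U_i\equiv1\pmod\ell$ and $G_{i-}/G_{i0}=\phi(U_i)$. Eliminating the free symbols, we find that the $\phi$-system and \eqref{4.2} hold up to signs, modulo $\ell^\mu$. In the $\phi$-system and in $U_0=\gamma_0$, both sides of each equation are congruent to $1$ modulo the odd prime $\ell$, so those signs are all positive. For $1\ls i\ls3m$, choose $t_i=\pm G_i-1$ with $U_i\equiv1+t_i\pmod{\ell^\mu}$. Lemma \ref{Lem4.1}(ii) now gives
$$\kappa(1-\kappa)(\gamma_0-1)\,Q(t_1,\ldots,t_{3m})\equiv0\pmod{\ell^\mu}.$$

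The factor in front of $Q$ is a fixed nonzero rational number. On the other hand, \eqref{5.11}, \eqref{4.4} and \eqref{5.14} give
$$|Q(t_1,\ldots,t_{3m})|\ll p^{sDg/(4|S|)}\ll\ell^{\mu/2}.$$
Since $\mu\gs\ord_\ell(B!)$ and $B$ is sufficiently large, it follows that $Q(t_1,\ldots,t_{3m})=0$. By \eqref{4.1}, $Q_0$ has a zero with coordinates in $C^{-2}\Z$, and every such zero is integral.
\end{proof}

\begin{remark}\label{Rem5.4}
Step 3 shows why two primes are inverted. As $\tau$ is not a $p$-adic unit, the size of $g$ can be read from the $p$-adic order of $v_{Dg}$. As the primes dividing $P$ are units of $R$, condition \eqref{5.6} allows $L_*$ to contain the arbitrarily large factor $Z$.
\end{remark}

\section{Proofs of Theorems \ref{Th1.1} and \ref{Th1.2} and Corollary \ref{Cor1.3}}

\begin{proof}[Proof of Theorem \ref{Th1.2}]
Let $\Gamma$ be the affine conic $\operatorname{Norm}_{K/\Q}(\xi)=1$, in the coordinates given by an integral basis of $K$. The field $K$ is imaginary, and $p$ is the only prime of $S$ which splits in it. By the unit theorem, the group $\Gamma(R)$ is finitely generated of rank one. It contains $\tau$. Hence there are positive integers $j_0,j_1$, depending only on $N$, with
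$$\{\xi^{j_0}:\xi\in\Gamma(R)\}=\{\tau^{j_1i}:i\in\Z\}.$$
We may assume that $B\gs j_1$. For $\xi,\xi'\in\Gamma(R)$, define $n$ and $k$ by
$$\tau^n=\tau^{B!}\xi^{j_0rB!/j_1}\quad\text{and}\quad\tau^k=(\xi')^{j_0}.$$
Then $n$ runs over all integers satisfying \eqref{5.2}, and $k$ runs over all multiples of $j_1$. The quantities $u_n,v_n,u_k,v_k$ and $F_t$ become polynomials with rational coefficients in the coordinates of $\xi$ and $\xi'$.

For each of the $J$ forms $L$, put
$$(X_L,Y_L)=\frac{F_E\,\Theta_\sigma(v_k)}{L(X,Y)}\,(X,Y).$$
Consider the rational map from $\Gamma\times\Gamma\times\mathbb P^1$ to an affine space whose components are the coordinates of $\xi$ and $\xi'$, the quotient $u_k/u_n$, all $X_L$ and $Y_L$, and all quotients $\Xi_t(X_L,Y_L)/F_t$. Let $V$ be the Zariski closure of its image. Then $\dim V\ls3$, and equations for $V$ can be computed from $Q_0$ by elimination.

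If $Q_0$ has an integral zero, then Theorem \ref{Th5.2} gives a point at which this map is defined and has all its components in $R$.

Conversely, take a point of $V$ with coordinates in $R$. It determines $n$ and $k$, and it satisfies every polynomial identity among the components of the map. So $u_n\mid u_k$ and $F_t\mid\Xi_t(X_L,Y_L)$ in $R$, and
$$L(X_L,Y_L)=F_E\,\Theta_\sigma(v_k)\ne0,\qquad X_LY_{L'}=X_{L'}Y_L$$
for all $L,L'$. Thus there are coprime integers $X,Y$ and elements $\mu_L\in R$ with $(X_L,Y_L)=\mu_L(X,Y)$. We have $\mu_LL(X,Y)=F_E\Theta_\sigma(v_k)$, which gives \eqref{5.6}.

Given $t\in I$, let $L$ be one of the forms $L_\emptyset$, and let $L'$ be a form $L_\flat$ or $L_\sharp$ whose set does not contain $t$. A prime of $R$ dividing $F_t$, $\mu_L$ and $\mu_{L'}$ would divide both $\Theta_P(v_k)$ and $\Theta_p(v_k)$, which is impossible. Since $F_t$ divides $\mu_L\Xi_t(X,Y)$ and $\mu_{L'}\Xi_t(X,Y)$, we get \eqref{5.5}. By Theorem \ref{Th5.3}, $Q_0$ has an integral zero.
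\end{proof}

\begin{proof}[Proof of Theorem \ref{Th1.1}]
Apply Theorem \ref{Th3.2} with $r=3$ to the variety given by Theorem \ref{Th1.2}. This produces $Q_1$. An algorithm for $\exists^4$ over $R$ would therefore decide HTP over $\Z$, contrary to Matiyasevich's theorem \cite{M70}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor1.3}]
A polynomial $Q_1\in\Z[z_1,\ldots,z_4]$ has a zero in $R^4$ exactly when its homogenization has an integral zero with $z_0$ a power of $N$. This proves (i). The product of the sixteen polynomials $Q_1(\pm z_1,\ldots,\pm z_4)$ is a polynomial in $z_1^2,\ldots,z_4^2$, and it has a zero in $R^4$ exactly when $Q_1$ does. This proves (ii).
\end{proof}

\end{document}
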